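# Polar foliations in positive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polar foliation of codimension at least two on a closed, simply connected, positively curved manifold is diffeomorphic to a polar foliation of a compact rank one symmetric space. This removes the group action from the theorem of Fang, Grove and Thorbergsson. The proof constructs the symmetric metric directly from the foliation and uses no buildings.

## 1. Introduction

A *polar foliation* is a singular Riemannian foliation with sections. Its *codimension* $k$ is the dimension of the sections. We always exclude the foliation by points. A *CROSS* is one of $S^n$, $\mathbb{CP}^n$, $\mathbb{HP}^n$, $\mathbb{OP}^2$ with its symmetric metric.

Alexandrino and Töben [AT] showed that a polar foliation with compact leaves on a simply connected manifold has no exceptional leaves, and that its leaf space is a Coxeter orbifold. Lytchak [Ly1] removed the compactness assumption. Transversally, such foliations therefore resemble the classical examples on symmetric spaces. The question is when they *are* those examples. For positively curved sections, the best previous results are the following.

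* Thorbergsson [Th] proved that irreducible polar foliations of codimension at least two on round spheres are homogeneous.
* Fang, Grove and Thorbergsson [FGT1, FGT2] proved that a polar *action* of cohomogeneity at least two on a closed, simply connected, positively curved manifold is equivariantly diffeomorphic to a polar action on a CROSS. See also Kramer and Lytchak [KL].
* Suppose the ambient space is *assumed symmetric*, compact and simply connected. If it has a polar foliation with spherical sections and one dual leaf, then it has rank one. This is due to Lytchak [Ly2] for $k\ge3$ and to Wiesendorf [Wie] for $k=2$.

We assume neither a group action nor a symmetric metric.

**Theorem A.** *Let $\mathcal F$ be a polar foliation of codimension at least two on a closed, simply connected manifold $M$ of positive sectional curvature. Then there is a diffeomorphism from $M$ onto a CROSS which carries $\mathcal F$ to a polar foliation.*

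In positive curvature any two points are joined by a broken horizontal geodesic [Wi2]. So Theorem A follows from the next result.

**Theorem B.** *Let $\mathcal F$ be a polar foliation of codimension $k\ge2$ on a closed, simply connected manifold $M$. Suppose that the sections have positive curvature and that any two points are joined by a broken horizontal geodesic. Then $M$ has a metric $g$ such that $(M,g)$ is a CROSS and $\mathcal F$ is polar for $g$, with the same sections. The Cayley plane occurs only if $k=2$.*

Polar foliations of CROSSes are classified; see [DV, DVG, DMR] and the references there. They include inhomogeneous examples of arbitrarily large codimension. Theorem A fails in codimension one, as the cohomogeneity one Eschenburg spaces show. Theorem B contains the cited results of Lytchak and Wiesendorf, because a symmetric space diffeomorphic to a CROSS has rank one. It also covers type $C_3$, where the horizontal geometry need not be covered by a building.

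**Method.** As in [FGT1, Ly2], we start from a round model of the section and from horizontal connectivity. We define $g$ by a Hamiltonian of spin Calogero–Moser form (§4) and prove that all its geodesics are closed (§5). The slices also define a bracket (§3). If this bracket satisfies the Jacobi identity, then $(M,g)$ is a Hopf quotient of a round sphere (§6). Otherwise $\dim M=16$ (§7), and $(M,g)$ is the Cayley plane (§§8–9).

Three steps adapt known devices: the use of invariant theory in Lemma 2.1 (compare [Me]), the pole count in Lemma 5.1 (compare [DG]), and the gradient product of quadratic functions in §9 (compare [MR]).

### Quoted results

**(Q1)** [Al, AT, Ly1]; see [Ly2, §2.1]. For a polar foliation of a closed simply connected manifold, the leaves are closed and $M/\mathcal F=\tilde\Sigma/W$. Here $W$ is a reflection group on the universal cover of a section, and its walls are exactly the singular points. Near each leaf, the normal exponential map identifies $\mathcal F$ in each normal space with an isoparametric foliation. The sections of the latter are the tangent spaces of the sections of $\mathcal F$.

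**(Q2)** [FGT1, §2]. A closed, simply connected, positively curved manifold with a nontrivial reflection group is equivariantly diffeomorphic to a round sphere with a linear reflection group.

**(Q3)** [Te, HPT]. Let $F$ be a compact isoparametric submanifold of a Euclidean space $V$. Then $TF$ is the orthogonal sum of the curvature distributions, one for each focal hyperplane, and their leaves are round spheres. The fibres of a focal map of $F$ are isoparametric in the normal spaces of the focal manifold, with the induced curvature data. Weyl-invariant polynomials on a section extend to polynomials on $V$ that are constant on the parallel submanifolds.

**(Q4)** An isoparametric hypersurface of a sphere has $1,2,3,4$ or $6$ principal curvatures [Mü]. If it has three, it is a conjugacy class of Hermitian $3\times3$ matrices over $\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$ [Ca]. If it has four, with multiplicities $(1,5)$ or $(2,3)$, it is a principal orbit of $SO(2)\times SO(7)$ on $\mathbb R^2\otimes\mathbb R^7$ or of $U(2)\times U(3)$ on $\mathbb C^2\otimes\mathbb C^3$, respectively [Ta, OT].

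**(Q5)** (Bott, Samelson, McCleary; see [FLS].) A closed manifold of dimension at least two with periodic geodesic flow has finite fundamental group. Its universal cover has the integral cohomology ring of a CROSS.

**(Q6)** [Wi1]. A Riemannian submersion from the round $S^{15}$ with connected $7$-dimensional fibres is congruent to the Hopf fibration.

We also use Hermann's theorem: the orbits of a locally finitely generated involutive module of vector fields are integral manifolds of its pointwise span.

## 2. Spherical structures

We will also need to work on principal bundles over $M$, so we first isolate the structure that is used.

Let $W$ be a finite reflection group on $\mathfrak a=\mathbb R^{k+1}$, where $k\geq2$. Choose a unit normal $\alpha$ to each wall and regard it also as a linear form. Let $\Delta$ be the set of these *roots*, and put $\Delta_r=\{\alpha\in\Delta:\alpha(r)=0\}$. A point $r$ is *regular* if $\Delta_r=\emptyset$, and a *generic wall point* if $|\Delta_r|=1$. Write $CM=M\times(0,\infty)$.

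**Definition.** A *spherical structure* on a connected manifold $M$ consists of a connected right $W$-manifold $L$ and a smooth surjection
$$\sigma:L\times(\mathfrak a\setminus0)\to CM,$$
which is the cone over a map $L\times S^k\to M$ and satisfies the following.

* **(S1)** $\sigma(cw,p)=\sigma(c,wp)$. If $\sigma(c,p)=\sigma(c',p')$, then $p'\in Wp$.
* **(S2)** For $r\neq0$, the map $q_r=\sigma(\cdot,r)$ is a submersion onto a submanifold $L_r$. Its fibres are called *$r$-residues*. There are a Euclidean bundle $\nu_r\to L_r$ and linear isometric embeddings $j_c=j^r_c:\mathfrak a\to(\nu_r)_{q_r(c)}$, smooth in $c$. For regular $v$, the map $c\mapsto j_c(v)$ embeds each residue $F$ as a compact connected isoparametric submanifold of the corresponding fibre $V$ of $\nu_r$. Its parallel normal fields are the $j(v')$, $v'\in\mathfrak a$. Its focal hyperplanes are the $j_c(\alpha^\perp)$, $\alpha\in\Delta_r$.
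* **(S3)** The rule $j_c(v)\mapsto\sigma(c,r+v)$ defines a diffeomorphism from a small disc bundle of $\nu_r$ onto an open subset of $CM$.

**Lemma 2.1.** *In the situation of Theorem B, $M$ has a spherical structure in which the $L_r$, $|r|=1$, are the leaves and the $\sigma(c,S^k)$ are the sections.*

*Proof.* The group $W$ of (Q1) is nontrivial, since otherwise broken horizontal geodesics could not leave a section. Identify $\tilde\Sigma$ with $S^k$ by (Q2). Let $L$ be the set of parametrized sections $c:\tilde\Sigma\to M$ that lift $\tilde\Sigma\to M/\mathcal F$. Evaluation at a regular point identifies $L$ with a regular leaf. Put $cw=c\circ w$ and $\sigma(c,tp)=(c(p),t)$ for $|p|=1$.

Give the cones the product metrics coming from the original metric. Let $\nu_r$ be the normal bundle of $L_r$. Let $j_c$ be the differential of $\sigma(c,\cdot)$ at $r$, composed with a fixed $W_r$-equivariant isometry from $\mathfrak a$ to the tangent space at $r$. Then (Q1) gives (S1) and (S2). Moreover
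$$\sigma(c,r+v)=\exp\big(j_c(h(v))\big)$$
for a germ $h$ of a $W_r$-equivariant diffeomorphism of $(\mathfrak a,0)$.

By the theorems of Solomon, Malgrange and Schwarz on equivariant maps, $h=\sum_i f_i(P_1,\dots,P_{k+1})\nabla P_i$. Here the $P_i$ are basic invariants of $W_r$ and the $f_i$ are smooth. By (Q3), $P_i$ extends to a fibrewise polynomial function on $\nu_r$. The extension is smooth, because it is smooth on the regular part of $\nu_r$. Its fibre gradient at $j_c(v)$ is $j_c(\nabla P_i(v))$. Hence $j_c(v)\mapsto j_c(h(v))$ is well defined and smooth. The same holds for $h^{-1}$, which proves (S3). ∎

Now fix any spherical structure.

**Lemma 2.2.** *For $r\in\alpha^\perp\setminus0$, consider the foliation of $L$ by the $\alpha$-curvature spheres of the $r$-residues, with the unit round metrics induced by $c\mapsto j^r_c(\alpha)$. These data do not depend on $r$.*

*Proof.* Let $p$ be a generic point of $\alpha^\perp$ near $r$. By (S3), the $p$-residues are the $\alpha$-curvature spheres of the $r$-residues. The transition map $j^p_c(v)\mapsto j^r_c(v+p-r)$ is smooth. Its fibre derivative at $0$ is linear and sends $j^p_c(\alpha)$ to $j^r_c(\alpha)$. It thus maps one unit sphere onto another, so the two metrics agree. The data are therefore locally constant on the connected set $\alpha^\perp\setminus0$. ∎

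Denote these spheres by $S_\alpha(c)$, their tangent bundle by $E_\alpha$, their metric by $g_\alpha$, and their dimension by $m_\alpha$. The antipode of $c$ in $S_\alpha(c)$ is $cs_\alpha$, where $s_\alpha$ is the reflection.

The $r$-residues are the leaves of $\bigoplus_{\alpha\in\Delta_r}E_\alpha$. The map $j(v)$ induces on them the metric $\sum\alpha(v)^2g_\alpha$. Varying $v$ gives the second fundamental form as well. So the $g_\alpha$ determine each residue, with its maps $j$, up to congruence.

We call the structure *transitive* if $\sum_\alpha E_\alpha=TL$.

## 3. A bracket and a connection

Form the external orthogonal sums
$$\mathcal E=\bigoplus_\alpha E_\alpha,\qquad \mathcal V=\mathfrak a\oplus\bigoplus_\alpha\mathcal V_\alpha ,$$
where $\mathcal V_\alpha$ is a second copy of $E_\alpha$. Let $\rho:\mathcal E\to TL$ be summation. For $X\in\mathcal E$ and $p\in\mathfrak a$, put $X(p)=\sum\alpha(p)X_\alpha\in\mathcal V$.

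Along an $r$-residue $F\subset V$, identify $\mathcal V_{\Delta_r}:=\mathfrak a\oplus\bigoplus_{\alpha\in\Delta_r}\mathcal V_\alpha$ isometrically with $F\times V$ by
$$p\mapsto j_c(p),\qquad X(p)\mapsto d_Xj(p).$$

Since $\dim\mathfrak a\ge3$, any two roots $\alpha,\beta$ lie in some $\Delta_r$. For sections $X$ of $E_\alpha$ and $Y$ of $E_\beta$, the Lie bracket $[X,Y]$ is therefore a section of $\bigoplus_{\gamma\in\Delta_r}E_\gamma\subset\mathcal E$. For a section $s$ of $\mathfrak a\oplus\mathcal V_\beta$, let $D_Xs$ be its ordinary derivative in $V$. By (Q3) and Lemma 2.2, neither definition depends on $r$.

Extend both operations additively. We obtain a skew bracket on the sections of $\mathcal E$, which satisfies the Leibniz rule, and a metric connection $D$ on $\mathcal V$ along $\mathcal E$. For constant $p$,
$$\rho[X,Y]=[\rho X,\rho Y],\quad D_Xp=X(p),\quad D_X(Y(p))-D_Y(X(p))=[X,Y](p).\tag{1}$$

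Along a residue, $D$ is an ordinary connection on $\mathcal V$. Along each $S_\alpha(c)$ it has trivial holonomy. The group $W$ permutes the residues by congruences. Hence it acts on $\mathcal V$ preserving $D$, by $wp\mapsto p$ and $X(wp)\mapsto (Xw)(p)$. Since $j_{cs_\alpha}=j_c\circ s_\alpha$ for $\alpha\in\Delta_r$, *the reflection $s_\alpha$ acts on $\mathcal V$ by parallel transport to the antipode in $S_\alpha(c)$.*

The structure of Lemma 2.1 is transitive. Indeed, if the sections $c$ and $c'$ meet, then $c$ and some $c'w$ lie in one residue. So $c$ and $c'$ are joined by a chain of curvature spheres. By hypothesis, $L$ is then a single orbit of $\rho(\Gamma\mathcal E)$. By (1) and Hermann's theorem, $\rho$ is onto.

From now on all structures are transitive. Put
$$K=\ker\rho,\qquad n=\dim M,\qquad N=k+\sum m_\alpha,\qquad d=\operatorname{rank}K=N-n .$$
Since $\rho$ is injective on $\bigoplus_{\alpha\in\Delta_r}E_\alpha$,
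$$\zeta\in K,\quad r\ne0,\quad \zeta(r)=0\quad\Longrightarrow\quad\zeta=0.\tag{2}$$

Let $R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$ and $J(X,Y,Z)=\sum_{\rm cyc}[X,[Y,Z]]$. By (1), both are tensors, $J$ takes values in $K$, $R(X,Y)\mathfrak a=0$, and
$$J(X,Y,Z)(p)=\sum_{\rm cyc}R(X,Y)Z(p).$$
In particular,
$$J(X,Y,Z)(r)=R(X,Y)Z(r)\qquad\text{if }X(r)=Y(r)=0.\tag{3}$$

**Proposition 3.1.** *If $R\ne0$, then $k=2$, the roots span $\mathfrak a$, and $d\ge4$.*

*Proof.* Let $X\in E_\alpha$, $Y\in E_\beta$, $Z\in E_\gamma$. If the three roots vanish at a common nonzero point, we can compute in one residue. This gives $R(X,Y)\mathcal V_\gamma=0$ and $J(X,Y,Z)=0$, and proves the first two assertions.

Now let $\alpha,\beta,\gamma$ be a basis, let $r$ span $\alpha^\perp\cap\beta^\perp$, and let $U\in E_\delta$. By (3) and the skew-symmetry of $R(X,Y)$,
$$\delta(r)^2\langle J(X,Y,Z),U\rangle=-\gamma(r)^2\langle J(X,Y,U),Z\rangle.\tag{4}$$
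Taking $U=Z$ shows that $J$ of three root vectors is orthogonal to each of them.

Since $R\neq0$, by (3) we may assume $\zeta=J(X,Y,Z)\ne0$. By (2) there is $U\in E_\delta$ with $\delta(r)\neq0$ and $\langle\zeta,U\rangle\ne0$. By (4), the element $\zeta_Z=J(X,Y,U)\in K$ is orthogonal to $X$ and $Y$ but not to $Z$. Construct $\zeta_X$ and $\zeta_Y$ in the same way. Then $\zeta,\zeta_X,\zeta_Y,\zeta_Z$ are linearly independent. ∎

## 4. The canonical metric

The regular part of $CM$ is $(L\times\mathfrak a_{\rm reg})/W$. Write covectors at $(c,p)$ as $(\eta,y)\in T_c^*L\times\mathfrak a$. Let $h_\alpha(\eta)$ be the squared $g_\alpha$-norm of $\eta|_{E_\alpha}$. Define a cometric by
$$H=|y|^2+\sum_{\alpha\in\Delta}\frac{h_\alpha(\eta)}{\alpha(p)^2}.\tag{5}$$

**Lemma 4.1.** *Let $u$ be a function on the regular part of a disc bundle in $\nu_r$, over an open subset of $L_r$. Suppose that $u(j_c(v))$ is a polynomial in $v$ whose coefficients are smooth in $c$. If $u$ extends smoothly across the generic wall points, then it extends smoothly to the whole disc bundle.*

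*Proof.* Work in one fibre $V$. In the coordinates $(c,v)$, a constant vector field on $V$ has the form $\partial_{w(c)}+\sum\alpha(v)^{-1}X_\alpha(c)$, with $w(c)\in\mathfrak a$ and $X_\alpha(c)\in E_\alpha$. The derivative of $u$ along this field is bounded near generic wall points. So it is again polynomial in $v$, of lower degree.

By induction, all sufficiently high derivatives of $u$ vanish on the set of regular and generic wall points. This set is open and connected. So $u$ is a polynomial of bounded degree on each fibre. Its coefficients depend smoothly on the base point, because $u$ is smooth on the regular part. ∎

**Proposition 4.2.** *$H$ extends to the cometric of a smooth cone metric $d\varrho^2+\varrho^2g$ on $CM$. The maps $\sigma(c,\cdot):S^k\to(M,g)$ are totally geodesic isometric immersions orthogonal to the leaves $L_r$. Every vector normal to a leaf is tangent to one of them.*

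*Proof.* Let $H_r$ be the expression (5) with the sum restricted to $\Delta_r$. Under $(c,p)\mapsto j^r_c(p)$ it becomes the fibrewise Euclidean cometric of $\nu_r$, which is smooth.

*Generic wall points.* Let $\Delta_p=\{\alpha\}$. Then $H=H_p+\sum_r(H_r-H_p)$, with one $r$ for each rank two system $\Delta_r$ containing $\alpha$. The term $H_p$ is smooth near $L_p$ by (S3). For each $r$ and small $\epsilon>0$, consider the correspondences
$$\sigma(c,p+v)\leftrightarrow j^p_c(v)\leftrightarrow j_c^{r+\epsilon p}(\epsilon v)\leftrightarrow\sigma\big(c,r+\epsilon(p+v)\big)\leftrightarrow j^r_c(p+v).$$
By (S3) and Lemma 2.2 they are diffeomorphisms for small $v$. So each $H_r$, and hence $H$, is smooth near $L_p$.

*Arbitrary points.* Use the chart $\nu_r$. Let $f,f'$ be local coordinate functions that are affine on the fibres. The function
$$H(df,df')\prod_{\gamma\notin\Delta_r}\gamma(r+v)^2$$
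satisfies the hypotheses of Lemma 4.1. The product is a $W_r$-invariant polynomial, so it is smooth on $\nu_r$, and it is positive near the zero section. Hence $H$ is smooth.

*Positivity.* A null covector of $H$ at the zero section of $\nu_r$ is null for $H_r$. So it is pulled back from a covector $\vartheta$ on $L_r$. Then $q_r^*\vartheta$ vanishes on every $E_\gamma$, and transitivity gives $\vartheta=0$.

Formula (5) shows that the metric is conical. It also shows that the geodesics with $\eta=0$ are straight lines in $p$. The remaining claims follow by continuity and (S2). ∎

In the situation of Theorem B, $\mathcal F$ is therefore polar for $g$, with the same sections. **It remains to prove that $(M,g)$ is a CROSS.**

## 5. All geodesics are closed

Call a smooth function $f$ on $CM$ *polynomial of degree $\ell$* if every $f(\sigma(c,\cdot))$ is a homogeneous polynomial of degree $\ell$. By (Q3), homogeneous $W$-invariant polynomials on $\mathfrak a$ give examples.

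**Lemma 5.1.** *Such an $f$ restricts to a polynomial of degree at most $\ell$ on each geodesic of $CM$. On each unit speed geodesic of $M$ it is a homogeneous polynomial of degree $\ell$ in $\cos t$ and $\sin t$.*

*Proof.* Write $H=|y|^2+U$. The geodesic vector field is
$$\mathcal X=y\cdot\partial_p-\tfrac12\,\partial_pU\cdot\partial_y+\tfrac12\mathcal X_U,$$
where $\mathcal X_U$ is the Hamiltonian field of $U$ on $T^*L$. The last two terms raise the degree in $\eta$ by $2$ and by $1$. Each of the three terms lowers the sum of the degrees in $p$ and $\eta$ by $1$.

Suppose $\Phi=\mathcal X^{\ell+1}f\neq0$. Let $\Phi_b$ be its nonzero component of lowest degree $b$ in $\eta$. It is rational in $p$, with poles only on the walls, and homogeneous of degree $-1-b<0$. So it has a pole along some wall $\alpha^\perp$.

The component of $\mathcal X^i\Phi$ of degree $b$ in $\eta$ is $(y\cdot\partial_p)^i\Phi_b$. Its pole along $\alpha^\perp$ has order greater than $i$.

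On the other hand, $\mathcal X^i\Phi$ is smooth on $T^*CM$. For bounded $(\eta,y)$, the covectors $(\alpha(p)\eta,y)$ stay bounded near a generic point of $\alpha^\perp$, by (5). So the pole has order at most $b$. For $i=b$ this is a contradiction.

The second assertion follows because the cone over a geodesic of $M$ is flat and totally geodesic. ∎

**Proposition 5.2.** *If $g$ is complete, every unit speed geodesic from $\sigma(c,p)\in M$ reaches $\sigma(c,-p)$ at time $\pi$. Hence $M$ is compact and its geodesic flow is $2\pi$-periodic.*

*Proof.* Let $S$ be the time $\pi$ map of the Hamiltonian $\vartheta\mapsto|\vartheta|$ on $T^*M\setminus0$. It is symplectic and commutes with positive scalings. Choose a homogeneous $W$-invariant polynomial $f$ of even degree that is not constant on $S^k$. By Lemma 5.1, $S$ preserves $f$, regarded as a function on $T^*M$. So $S$ commutes with the Hamiltonian flow of $f$, which translates the fibres by multiples of $df$.

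Let $x=\sigma(c,p)$ be regular with $df_x\ne0$, and let $\vartheta\in T_x^*M$ be independent of $df_x$. For $s>0$, the covectors $S(\vartheta)$, $S(\vartheta+s\,df)$ and $S(\vartheta/s+df)$ have the same foot point. Letting $s\to\infty$, we see that this is the foot point of $S(df)$. It equals $\sigma(c,-p)$, because $\nabla f$ is tangent to the section. The general case follows by continuity. ∎

## 6. Lifting, and the flat case

**Lemma 6.1.** *Let $M$ be closed and simply connected. Let $\mathcal B\to L$ be a Euclidean bundle with a flat metric connection along $\mathcal E$, whose holonomy on every curvature sphere is trivial. Then there is a connected principal $G$-subbundle $\hat L\to L$ of the orthonormal frame bundle, whose tangent spaces are spanned by the horizontal lifts of $\mathcal E$. It defines a transitive spherical structure on a principal $G$-bundle $\hat M\to M$. The group $G$ is connected, the canonical metric of $\hat M$ is complete and $G$-invariant, and $\hat M\to M$ is a Riemannian submersion.*

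*Proof.* By flatness, the horizontal lifts of sections of $\mathcal E$ form an involutive module. Let $\hat L$ be one of its orbits. By Hermann's theorem and transitivity, $\hat L\to L$ is a surjective submersion. The orthogonal group permutes the orbits. So $\hat L$ is a principal bundle for its stabilizer $G$, a Lie subgroup which need not be closed a priori.

A residue $F\subset V$ is homotopy equivalent to the regular part of $V$. Hence $\pi_1F$ is normally generated by the meridians of the codimension two strata. These meridians are the curvature circles belonging to the walls of one chamber. The connection therefore has trivial holonomy on $F$, and the horizontal lifts of $F$ map diffeomorphically onto $F$.

Lift each simple reflection to the antipodal map of the lifted curvature spheres. The Coxeter relations hold, because each can be checked in one lifted rank two residue. For the same reason, the resulting $W$-action permutes the lifted curvature spheres, and hence the lifted residues.

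Let $\bar C$ be the closed chamber. Define $C\hat M$ as the quotient of $\hat L\times(\bar C\setminus0)$ in which $(\hat c,p)\sim(\hat c',p)$ when $\hat c,\hat c'$ lie in one lifted $p$-residue. Extend the quotient map to $\hat\sigma$ by (S1). Then $G$ acts freely on $C\hat M$, with quotient $CM$.

A local smooth choice of lifts of the $r$-residues gives a section $\sigma(c,p)\mapsto\hat\sigma(\hat c,p)$ over part of the chart (S3) at $r$. Near a point $\sigma(c,p_1)$, the transition function between two such sections depends only on $c$. It is smooth in $c$ and constant on $p_1$-residues. So it is the pullback to $\nu_{p_1}$ of a smooth function on $L_{p_1}$.

Thus $\hat M\to M$ is a smooth principal bundle, and (S1)–(S3) hold with the pulled back bundles $\nu_r$. The structure is transitive by the construction of $\hat L$. By (5), its metric is $G$-invariant and submerses onto $g$. It is complete because the quotient $M$ is compact. Finally, $G$ is connected because $\hat M$ is connected and $\pi_1M=0$. ∎

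**Proposition 6.2.** *If $M$ is closed and simply connected and $R=0$, then $(M,g)$ is a round sphere, a complex projective space or a quaternionic projective space.*

*Proof.* Apply Lemma 6.1 to $(\mathcal V,D)$. View a frame $\hat c$ as an isometry $\mathcal V_c\to\mathbb R^{N+1}$, and put $\varphi(\hat\sigma(\hat c,p))=\hat c(p)$. Along a lifted residue, $\hat c|_{\mathfrak a}$ is $j_c$ followed by a fixed linear isometric embedding. So $\varphi:C\hat M\to\mathbb R^{N+1}$ is well defined, and it is smooth and fibrewise affine in the charts (S3).

Its derivative sends $v\in\mathfrak a$ to $\hat c(v)$, and the lift of $X\in\mathcal E$ to $\hat c(X(p))$. By (5), $\varphi$ is a local isometry on the regular part, hence everywhere. As $\hat M$ is complete, $\varphi$ identifies it with $S^N$.

The connected group $G$ now acts freely, properly and linearly on $S^N$. So it is trivial, or it is $S^1$ or $S^3$ with a Hopf action. ∎

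By Proposition 3.1, this proves Theorem B for $k\ge3$.

## 7. The non-flat case has dimension sixteen

For the rest of the paper, $M$ is closed and simply connected and $R\ne0$. So $k=2$ and $d\ge4$. By (Q4), $W$ has type $A_1\times I_2(l)$, $A_3$ or $C_3$.

In type $C_3$ we write the roots as $a_i=e_i$, of multiplicity $m'$, and $b_{ij}^\pm=(e_i\pm e_j)/\sqrt2$, of multiplicity $m$. We put $P=L_{e_1}$. Then
$$n=\dim P+2m+2m'+2.\tag{6}$$

**Proposition 7.1.** *$M$ has the integral cohomology of $\mathbb{OP}^2$, and $d=7$. Either $W$ is reducible, or it has type $C_3$ with $(m,m')=(1,5)$ or $(2,3)$.*

*Proof.* Fix a regular point $x$. By Proposition 5.2, every geodesic from $x$ has a conjugate point of multiplicity $n-1$ at each positive multiple of $\pi$. Since this nullity is constant, the number $i$ of conjugate points in $(0,\pi)$ does not depend on the direction. Reversing geodesics shows that every interval $(j\pi,(j+1)\pi)$ contains the same number.

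Along a generic geodesic in a section, the leaf through $x$ has $\sum m_\alpha+k-1=N-1$ focal points per length $\pi$. They come from the wall crossings and from the conjugate points of $S^k$. By Sturm comparison for Lagrangian families of Jacobi fields, the numbers of focal and conjugate points on $(0,T)$ differ by a bounded amount. So $i+n-1=N-1$, that is, $i=d$. By Morse theory,
$$H_s(\Omega M;\mathbb F_2)=0\qquad\text{for }d<s<N-1=d+n-1.\tag{7}$$

By (Q5), $M$ is a cohomology CROSS. Put $a=1$ for a sphere, and otherwise let $a\in\{2,4,8\}$ be the degree of the generator. Put $\lambda=n+a-2$. By the Eilenberg–Moore spectral sequence, $H_*(\Omega M;\mathbb F_2)$ is nonzero exactly in the degrees $j\lambda$ and $j\lambda+a-1$, $j\ge0$. The gaps between consecutive degrees are $a-1$ and $n-1$. So (7) forces $N-1$ to be a positive multiple of $\lambda$. We claim that
$$N-1<2\lambda.\tag{8}$$

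In types $A_1\times I_2(l)$ and $A_3$, some residue has dimension at least $\frac12\sum m_\alpha$. Then $N-1\le2\dim L+1=2n-3$, which gives (8).

In type $C_3$ we have $N-1=6m+3m'+1$. By (6), it suffices to show
$$m\le\dim P+a-1.\tag{9}$$

Let $m\geq2$, and consider the space $\Omega_P$ of paths from $P$ to a generic point. Its geodesics lie in one section. Counting wall crossings, one has index $0$, one has index $m$, and all others have index at least $2m\ge m+2$. Hence $H_m(\Omega_P;\mathbb F_2)\ne0$. Since $m<\lambda$, the Serre spectral sequence of $\Omega M\to\Omega_P\to P$ gives (9).

Let $m=1$. Then (9) can fail only if $M$ is a homology sphere and $P$ is a point. In that case $L$ is a single $e_1$-residue $F\subset V$. The group $H_1(L;\mathbb F_2)\cong H_2(M,M_{\rm reg};\mathbb F_2)$ has dimension equal to the number of multiplicity one walls of the chamber $p_1>p_2>p_3>0$. The same computation in $V$ counts only those walls that contain $e_1$. The wall of $b_{12}^-$ is counted the first time but not the second, a contradiction.

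This proves (8). So $N-1=\lambda$ and $d=a-1$. As $d\geq4$, we get $a=8$, $n=16$ and $\sum m_\alpha=21$. Type $A_3$ has six equal multiplicities and is excluded. In type $C_3$ we have $2m+m'=7$, with $m\in\{1,2,4,8\}$ by (Q4). ∎

**Corollary 7.2.** *Every bundle $\mathcal B$ as in Lemma 6.1 has a global parallel frame.*

*Proof.* By Proposition 5.2 and (Q5), $\hat M$ is compact, $\pi_1\hat M$ is finite, and the universal cover of $\hat M$ is a cohomology CROSS. Since $M$ is $7$-connected, $\pi_iG=\pi_i\hat M$ for $i\le3$. So $G$ is compact with finite fundamental group. If $G$ were nontrivial, the universal cover of $\hat M$ would be $2$-connected with $H_3\ne0$. No CROSS of dimension at least $16$ has $H_3\neq0$. Thus $G$ is trivial, and $\hat L$ is a parallel frame. ∎

## 8. A quadratic function

Let $\mathcal Q$ be the space of smooth functions on $CM$ that are polynomial of degree $2$.

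**Proposition 8.1.** *$\mathcal Q$ contains a function that is not constant on $M$.*

If $W$ is reducible, take the squared norm of the projection onto a proper nonzero invariant subspace. So assume type $C_3$. Put $(\mathbb F,s)=(\mathbb R,7)$ if $m=1$ and $(\mathbb F,s)=(\mathbb C,3)$ if $m=2$. We will construct a flat bundle modelled on the Hermitian $3\times3$ matrices over $\mathbb F$.

### 8.1. The rank two models

Let $\{i,j,l\}=\{1,2,3\}$. By (Q4), an $e_l$-residue is described by
$$j_c(e_i)=v_i\otimes w_i,\qquad j_c(e_j)=v_j\otimes w_j,$$
where $(v_i,v_j)$ and $(w_i,w_j)$ are orthonormal pairs in $\mathbb F^2$ and $\mathbb F^s$. Along $S_{a_j}$ only $w_j$ moves, and it ranges over the unit sphere of $w_i^\perp$. The map $c\mapsto\mathbb Fv_i$ is a homothety from each $S_{b_{ij}^\pm}$ onto $\mathbb{FP}^1$. Moreover
$$\mathcal V_{b_{ij}^\mp}=\{\xi\,v_j\otimes w_i\pm\bar\xi\,v_i\otimes w_j:\ \xi\in\mathbb F\}.\tag{10}$$
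Hence
$$\mathcal V_{ij}:=\mathcal V_{b_{ij}^+}\oplus\mathcal V_{b_{ij}^-}=\mathcal U_{ij}\oplus\mathcal U_{ji},\qquad\text{where }\ \mathcal U_{ij}=\mathbb F\,v_j\otimes w_i.$$
Intrinsically, $\mathcal U_{ij}$ is the kernel of the second fundamental form of $\mathcal V_{ij}\subset\mathcal V$ along $S_{a_j}$. So it is a smooth bundle on $L$. It projects homothetically onto each $\mathcal V_{b_{ij}^\pm}$.

Let $\Lambda_{ij}\subset E_{b_{ij}^+}\oplus E_{b_{ij}^-}$ consist of the motions $\dot v_i=\xi v_j$, $\dot v_j=-\bar\xi v_i$ with $w_i,w_j$ fixed. Evaluation at $e_i$ and at $e_j$ maps $\Lambda_{ij}$ isomorphically onto $\mathcal U_{ij}$ and $\mathcal U_{ji}$, respectively.

**Lemma 8.2.** *Along each $e_i$-residue, the bundle $\mathcal U_i:=\mathcal U_{ij}\oplus\mathcal U_{il}$ is $D$-parallel and flat.*

*Proof.* Take $i=1$. Let $F$ be an $e_1$-residue, with coordinates $v_2\otimes w_2$ and $v_3\otimes w_3$. Along $F$, the connection $D$ preserves $\mathcal V'=\mathcal V_{a_1}\oplus\mathcal V_{12}\oplus\mathcal V_{13}$. Put $\mathcal T=\mathcal V_{b_{12}^-}$. It is parallel along $S_{a_3}$, because $a_3$ and $b_{12}^-$ span a system of type $A_1\times A_1$.

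On two families of spheres in $F$ there are distinguished isometries $\mathcal T\to\mathbb Fv_2$, which we call *admissible*.

(a) On $S_{b_{23}^-}$, the Hermitian matrix model gives a parallel isometry $\mathcal V_{b_{12}^-}\oplus\mathcal V_{b_{13}^-}\to\mathbb F^2$ that takes $\mathcal T$ to $\mathbb Fv_2$. It is unique up to a unit scalar. We restrict it to $\mathcal T$.

(b) On $S_{a_2}$, the line $\mathbb Fv_2$ is constant. Take the coordinate $\sqrt2\,\xi$ on $\mathcal T$ given by (10) in the $e_3$-residue containing this sphere. Follow it by any constant real-linear isometry $\mathbb F\to\mathbb Fv_2$.

*Step 1. It suffices to find an isometry $\theta:\mathcal T\to\mathbb Fv_2$, on an open dense subset of $F$, that is parallel along $S_{a_3}$ and admissible on the spheres (a) and (b).*

Shrink the subset so that it is $W_{e_1}$-invariant. Extend $\theta$ to a $W_{e_1}$-invariant map $\Theta:\mathcal V'\to\mathbb F^2$ that vanishes on $\mathcal V_{a_1}$. This is possible because $W_{e_1}$ permutes the other four summands transitively and the stabilizer of $\mathcal T$ is generated by $s_{a_3}$. Recall that reflections act by parallel transport to antipodes.

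On a sphere (a), $\Theta$ agrees on $\mathcal V_{b_{12}^-}\oplus\mathcal V_{b_{13}^-}$ with the parallel isometry in (a). Applying $s_{a_2}s_{a_3}$ shows that it is also parallel on $\mathcal V_{b_{12}^+}\oplus\mathcal V_{b_{13}^+}$.

On a sphere (b), $\Theta$ is parallel on $\mathcal V_{b_{13}^\pm}$, by invariance and the condition along $S_{a_3}$. In the model of the $e_3$-residue, passing to the antipode changes the sign of the second term in (10). So on $\mathcal V_{a_1}\oplus\mathcal V_{12}$, the map $\Theta$ is a constant linear map applied to the component in the constant space $\mathcal U_{12}$.

By invariance, $\Theta$ is parallel along all curvature spheres of $F$. The orthogonal complement of its kernel is $\mathcal U_1$. So $\mathcal U_1$ is parallel and flat on a dense open set, and hence on $F$.

*Step 2. The case $m=1$.* The line bundle $\operatorname{Hom}(\mathcal T,\mathbb Rv_2)$ is trivial on the circles (a), which normally generate $\pi_1F$. So it has a unit section $\theta$. The conditions of Step 1 are automatic, since $O(1)$ is discrete.

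*Step 3. The case $m=2$: a parallel section.* Let $q=q_{e_1}$ and $x=q(F)\in P$. For $\vartheta\in T_x^*P$, define a section $\tau$ of $\mathcal V'|_F$ by
$$\langle\tau,X(e_1)\rangle=\vartheta(dq\,\rho X).$$
Let $Y$ be a section of $\bigoplus_{\alpha\in\Delta_{e_1}}E_\alpha$. Then $dq\,\rho Y=0$ and $Y(e_1)=0$, so (1) gives
$$Y\langle\tau,X(e_1)\rangle=\vartheta(dq\,[\rho Y,\rho X])=\langle\tau,D_Y(X(e_1))\rangle.$$
Thus $\tau$ is parallel, and hence $W_{e_1}$-invariant.

The map $\vartheta\mapsto\tau$ is injective, and $\dim P=4>3=\operatorname{rank}\mathcal V_{a_1}$ by (6). So we can choose $\vartheta$ such that the $\mathcal T$-component $t$ of $\tau$ is not identically zero. As $t$ is parallel along $S_{a_3}$, we can write $|t|^2=f(v_2\otimes w_2)$.

*Step 4. There are complex linear forms $\mu$ on $\mathbb C^2$ and $z$ on $\mathbb C^3$ with*
$$f(v\otimes w)=|\overline{\mu(v)}+z(w)|^2.\tag{11}$$

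Pull $\vartheta$ back to $\nu_{e_1}$ and put $n_i=v_i\otimes w_i$. By (5), its squared norm at $p_2n_2+p_3n_3$ is
$$|\tau_{a_1}|^2+\sum_{i=2,3}\left(\frac{f(n_i)}{(1-p_i)^2}+\frac{f(-n_i)}{(1+p_i)^2}\right).$$
This is a smooth function near $0\in\mathbb C^2\otimes\mathbb C^3$. Its linear Taylor term shows that the odd part of $f$ is the restriction of a real linear form. Its quadratic term shows that the even part is the restriction of a real quadratic form for which $n_2$ and $n_3$ are always orthogonal.

Such quadratic forms make up a $U(2)\times U(3)$-module. The module of all real quadratic forms is the sum of the inequivalent irreducible modules
$$\mathbb R,\quad \mathfrak{su}(2),\quad\mathfrak{su}(3),\quad\mathfrak{su}(2)\otimes\mathfrak{su}(3),\quad S^2\otimes S^2,\quad\textstyle\bigwedge^2\otimes\bigwedge^2.$$
In matrix coordinates, the last three contain $\operatorname{Re}(x_{11}\bar x_{22})$ and $\operatorname{Re}(x_{11}x_{22}\pm x_{12}x_{21})$, which violate the condition. Therefore
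$$f(v\otimes w)=A(v)+B(w)+2\operatorname{Re}\beta(v,w),$$
with $A,B$ Hermitian and $\beta$ complex bilinear. Normalize $B$ to have least eigenvalue $0$. Then $A\geq0$.

On a sphere (b), $v$ is fixed and $w$ ranges over the unit sphere of a complex plane $\Pi\subset\mathbb C^3$. By (10), in an admissible frame $t=\kappa+Zw$. Here $\kappa$ is constant, and $Z:\Pi\to\mathbb C$ is real-linear and either zero or onto. So
$$A(v)+B(w)=|\kappa|^2+|Zw|^2,\qquad\operatorname{Re}\beta(v,w)=\operatorname{Re}(\bar\kappa Zw).\tag{12}$$

Suppose $B$ has rank $2$. For generic $\Pi$, the form $B|_\Pi$ is definite and not scalar. Then $\kappa\ne0$ and $Z$ is onto. So $\beta(v,\cdot)|_\Pi$ is nonzero, and its kernel is the line on which $B|_\Pi$ is least. By density, every unit vector $w\in\ker\beta(v,\cdot)$ minimizes $B$ on every plane containing $w$. Thus $B$ vanishes on a complex plane, a contradiction.

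Hence $B=|z|^2$ for a linear form $z$. If $z\neq0$, then (12) gives $|Zw|=|z(w)|$ and $|\kappa|^2=A(v)$. So $\beta(v,w)=\mu(v)z(w)$ with $|\mu|^2=A$. If $z=0$, then $Z=0$ and $\beta=0$, and (a) shows that $A$ has rank at most one. This proves (11).

*Step 5. Construction of $\theta$.* Put $t_0=(\overline{\mu(v_2)}+z(w_2))\,v_2$. This is a well defined section of $\mathbb Cv_2$ with $|t_0|=|t|$, and it is nonzero on a dense open set. Orient $\mathcal T$ by the frames (a). Let $\theta$ be the orientation preserving isometry with $\theta(t)=t_0$. It is parallel along $S_{a_3}$.

On a sphere (a), $w_2$ is an antilinear function of $v_2$. So $t_0$ is the projection of a constant vector of $\mathbb C^2$ to $\mathbb Cv_2$. In an admissible frame the same is true of $t$. Since $|t|=|t_0|$, the two vectors differ by a phase. So $\theta$ is admissible there.

On a sphere (b), we have $t=\kappa+Zw$ and $t_0=\kappa_0+Z_0w$, with equal norms. As $Z$ and $Z_0$ have kernels, $|\kappa|=|\kappa_0|$. So the real-linear maps $(u,w)\mapsto u\kappa+Zw$ and $(u,w)\mapsto u\kappa_0+Z_0w$ on $\mathbb R\oplus\Pi$ have the same Gram form. Hence some admissible frame takes $t$ to $t_0$. We must show that it can be chosen to preserve orientation.

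If $z|_\Pi=0$, then $t$ is constant and we may choose the frame so. On the remaining spheres the frame is unique and varies continuously. These spheres form a connected family, so it suffices to check one of them.

Choose $c\in F$ with $\mu(v_2)=z(w_2)=0$ and with $w_3$ generic. Then $t$ and $t_0$ vanish at $c$, and their derivatives at $c$ have equal norms. So $dt_0=O\circ Dt$ at $c$, for an isometry $O$. The map $dt_0$ is onto when restricted to either of the spheres (a) and (b) through $c$. Hence $O$ is the value at $c$ of both admissible frames. The frame (a) preserves orientation, so the frame (b) does too. ∎

**Lemma 8.3.** *Along the residues with roots $\{a_3,b_{12}^+\}$ or $\{a_3,b_{12}^-\}$, the bundle $\mathcal U=\mathcal U_{13}\oplus\mathcal U_{23}$ is parallel and flat. The same holds after permuting the indices.*

*Proof.* The bundle $\mathcal U$ is parallel along $S_{a_3}$ by §8.1. Along $S_{b_{12}^\pm}$ it is the orthogonal complement of the parallel bundle $\mathcal U_3$ in the parallel bundle $\mathcal V_{13}\oplus\mathcal V_{23}$.

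Take $X\in E_{a_3}$, $Z\in\Lambda_{13}$, and $Y^++Y^-\in\Lambda_{12}$ with $Y^\pm\in E_{b_{12}^\pm}$. By Lemma 8.2, $R(Z,X)$ annihilates $\mathcal U_2$. So (3) at $e_2$, together with (2), gives $J(Z,X,Y^++Y^-)=0$. Put
$$\zeta=J(X,Y^-,Z)=-J(X,Y^+,Z).$$
By (3) and parallelism, both $\zeta(e_1+e_2)$ and $\zeta(e_1-e_2)$ lie in $\mathcal U$. Hence $\zeta(e_2)\in\mathcal U$. This vector has no $\mathcal V_{13}$-component, so it lies in $\mathcal U_{23}\subset\mathcal U_2$.

But $\zeta(e_2)=R(Z,X)Y^-(e_2)$ is orthogonal to $\mathcal U_2$, since $R(Z,X)$ is skew. So $\zeta=0$ by (2). Now (3) gives $R(X,Y^\pm)\,\mathcal U_{13}=0$. The argument for $\mathcal U_{23}$ is symmetric. ∎

### 8.2. Proof of Proposition 8.1

Let $\mathcal B=\mathbb R^3\oplus\Lambda_{12}\oplus\Lambda_{13}\oplus\Lambda_{23}$. For $\varepsilon\in\{\pm1\}^3\subset\mathfrak a$, the system $\Delta_\varepsilon$ has type $A_2$ and contains exactly one root of each pair $b_{ij}^\pm$. For $Z\in\Lambda_{ij}$ with $i<j$, let $Z^\varepsilon$ be the corresponding component. Define an isomorphism $I_\varepsilon:\mathcal B\to\mathcal V_{\Delta_\varepsilon}$ by
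$$I_\varepsilon(x)=\varepsilon x,\qquad I_\varepsilon\big((x_i-x_j)Z\big)=Z^\varepsilon(\varepsilon x)\qquad(x\in\mathbb R^3),$$
where $\varepsilon x$ is the coordinatewise product. All the $I_\varepsilon$ induce the same metric on $\mathcal B$.

Define a metric connection $D'$ on $\mathcal B$ along $\mathcal E$ as follows.

* Along a root $b=b_{ij}^\pm$, put $D'=I_\varepsilon^{-1}DI_\varepsilon$, where $b\in\Delta_\varepsilon$.
* Along $a_l$, the constant sections of $\mathbb R^3$ are parallel. On $\Lambda_{ij}$, use $D$ through evaluation $\Lambda_{ij}\to\mathcal U_{ij}$ at $e_i$, where $i\ne l$.

In the second rule, if $l\notin\{i,j\}$, both choices give the connection of $\mathcal V_{b_{ij}^\pm}$, by Lemma 8.2.

To check the first rule, take $b=b_{23}^\pm$. Up to an overall sign, the two choices of $\varepsilon$ differ only in $\varepsilon_1$. They clearly give the same connection on $\mathbb R^3\oplus\Lambda_{23}$. On $\Lambda_{12}\oplus\Lambda_{13}$, the map $\varepsilon_1I_\varepsilon$ is evaluation at $e_1$, followed by projection from $\mathcal U_1$ to a parallel summand of $\mathcal V_{12}\oplus\mathcal V_{13}$. So both choices give $D|_{\mathcal U_1}$.

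Like $D$, the connection $D'$ has trivial holonomy on curvature spheres. We check flatness on the three kinds of rank two residues.

* *Type $A_2$.* Here $\mathcal B\cong\mathcal V_{\Delta_\varepsilon}$, which is flat.
* *Type $C_2$, say at $e_1$.* The summand $\Lambda_{12}\oplus\Lambda_{13}\cong\mathcal U_1$ is flat by Lemma 8.2. Let $\pi_i$ be the orthogonal projection of $\mathbb F^2$ onto $\mathbb Fv_i$. Identify $\mathbb R^3\oplus\Lambda_{23}$ with $\mathbb R\oplus\operatorname{Herm}_2(\mathbb F)$ by
$$x\mapsto(x_1,\ x_2\pi_2+x_3\pi_3),\qquad Z\mapsto (0,\ d_{Z^\varepsilon}\pi_2)=(0,\ \tfrac12d_Z\pi_2).$$
By §8.1, this identification turns $D'$ into the ordinary derivative along every curvature sphere of the residue.
* *Type $A_1\times A_1$, say $\{a_3,b\}$ with $b=b_{12}^\pm$.* The third coordinate vector is parallel. The map $I_\varepsilon$ identifies $\mathbb R^2\oplus\Lambda_{12}$ with the flat bundle $e_3^\perp\oplus\mathcal V_b$. Evaluation at $e_1\mp e_2$ identifies $(\Lambda_{13}\oplus\Lambda_{23},D')$ with $(\mathcal U,D)$; along $b$ this uses $Z^\varepsilon(\varepsilon)=0$. The latter bundle is flat by Lemma 8.3.

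By Corollary 7.2 there is a parallel section of $\mathcal B$ whose $\mathbb R^3$-component $(x_1,x_2,x_3)$ equals $(1,0,0)$ at some point. Put
$$u(\sigma(c,p))=\sum_i x_i(c)\,p_i^2.$$

Along $S_{a_l}$ all the $x_i$ are constant. Along $S_b$ with $b=b_{ij}^\pm$, the functions $x_i+x_j$ and $x_l$ are constant, and $x_i-x_j$ is a linear function of $j_c(b)$. Also $p_i^2-p_j^2=2b_{ij}^+(p)\,b_{ij}^-(p)$. It follows that $u$ is well defined on the regular part and smooth across the generic wall points. By Lemma 4.1 it is smooth on $CM$. It is not constant on $M$. ∎

## 9. Recognition of the Cayley plane

**An idempotent.** By Lemma 5.1, an element of $\mathcal Q$ is determined by its $2$-jet at one point. So $\dim\mathcal Q<\infty$. If $u\in\mathcal Q$, its derivative along $E_\alpha$ vanishes on $\alpha^\perp$ and is thus divisible by $\alpha(p)$. Formula (5) then shows that $|\nabla u|^2\in\mathcal Q$.

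Take the function of Proposition 8.1, and let $x\in M$ be a minimum point of its restriction to $M$. Subtracting a multiple of $\varrho^2$ and rescaling shows that the compact convex set
$$\Big\{u\in\mathcal Q:\ u\ge0,\ u(x)=0,\ \int_Mu=1\Big\}$$
is nonempty. The map $u\mapsto|\nabla u|^2/\int_M|\nabla u|^2$ preserves this set. By Brouwer's theorem and rescaling, there is a nonzero $u\in\mathcal Q$ with $u(x)=0$ and $|\nabla u|^2=4u$. Its restriction $f$ to $M$ is nonconstant and satisfies
$$|\nabla f|^2=4f(1-f).$$

**Tubes.** The critical sets of $f$ are $B_0=f^{-1}(1)$ and $B_1=f^{-1}(0)$. At a point of $B_1$, the last equation shows that $\frac12\operatorname{Hess}f$ is an orthogonal projection. Lemma 5.1 gives
$$f(\exp tv)=\tfrac12\operatorname{Hess}f(v,v)\sin^2t\qquad(|v|=1).$$
So the components of $B_1$ are totally geodesic submanifolds. Their normal geodesics are gradient lines, on which $f=\sin^2t$. The same applies to $B_0$ and $1-f$.

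Hence $M\setminus(B_0\cup B_1)=Y\times(0,\pi/2)$, with $f=\cos^2t$ and $g=dt^2+g_t$. The manifold $Y$ is identified with the unit normal bundle of each $B_i$.

**The form of the metric.** On the cone put $p_0=\varrho\sin t$ and $p_1=\varrho\cos t$, so that $u=p_1^2$. The cometric is $y_0^2+y_1^2+U$, where $U$ is a function on $T^*Y$ depending on $(p_0,p_1)$, homogeneous of degree $-2$ in these variables. Along geodesics, $\ddot u=2y_1^2-p_1\partial_1U$. By Lemma 5.1 this quantity is conserved.

In its time derivative, the coefficient of $y_0$ gives $\partial_0\partial_1U=0$. The term free of $y$ gives $\{U,p_1\partial_1U\}=0$, where the Poisson bracket is that of $T^*Y$. By homogeneity, there are fibrewise quadratic functions $h_0,h_1$ on $T^*Y$ with
$$g_t^{-1}=\frac{h_0}{\sin^2t}+\frac{h_1}{\cos^2t},\qquad\{h_0,h_1\}=0.\tag{13}$$

Let $t$ tend to $0$ and to $\pi/2$. Smoothness of $g$ shows that $h_i$ is the cometric along the unit round fibres of $Y\to B_i$. It also shows that $h_{1-i}$, on covectors pulled back from $B_i$, is the cometric of $B_i$. So each fibre of $Y\to B_{1-i}$ maps to $B_i$ by a Riemannian submersion.

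**Dimensions.** Suppose a component of some $B_i$ is a hypersurface. Then $h_i=0$ on the adjacent components of $Y$. So $h_{1-i}$ is nondegenerate there, and the opposite ends are points. Since $M$ is simply connected, it is then a union of two discs, contradicting Proposition 7.1. So all codimensions are at least two, and $Y$, $B_0$, $B_1$ are connected.

Let $b_i=\dim B_i$. By symmetry assume $b_0\le b_1$. The submersion $S^{15-b_0}\to B_1$ gives $b_0\le7$. So the inclusion $B_1\simeq M\setminus B_0\to M$ is $8$-connected. Thus $B_1$ is $7$-connected with $H_8\ne0$, and Poincaré duality gives $b_1=8$.

In the same way $B_0$ is $6$-connected, so it is a point or a homotopy $7$-sphere. Since $3=\chi(M)=\chi(B_0)+\chi(B_1)$ and $\chi(B_1)=2$, it is a point.

**Conclusion.** Now $(Y,h_0)$ is the unit sphere $S^{15}$. By (Q6), $Y\to B_1$ is the Hopf fibration. Regard $h_1$ as a symmetric tensor on $S^{15}$. Its kernel is the horizontal distribution, and by (13) it is a Killing tensor. For horizontal $X$ and vertical $V$, the Killing equation gives
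$$(\nabla_Xh_1)(V,V)=-2(\nabla_Vh_1)(X,V)=2h_1(\nabla_VX,V)=0,$$
because the fibres are totally geodesic.

So $h_1$ is invariant under horizontal transport. The holonomy of the Hopf fibration acts on a fibre as $SO(8)$. Hence $h_1$ is a constant multiple of the vertical part of $h_0$. Both make the fibres unit spheres, so the constant is $1$. Now (13) becomes
$$g=dt^2+\sin^2t\;g_{\rm hor}+\sin^2t\cos^2t\;g_{\rm ver}.$$
This is the metric of $\mathbb{OP}^2$ in polar coordinates. It holds on a dense open set, so $g$ is locally symmetric. As $M$ is complete and simply connected, $(M,g)$ is isometric to $\mathbb{OP}^2$.

Together with Propositions 3.1, 4.2 and 6.2, this proves Theorem B, and hence Theorem A. ∎
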